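\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\one}{\mathbf 1}

\title[Nef and effective cones of powers of a curve]{The nef and effective cones of powers of a very general curve of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a very general complex curve of genus $g$. For every fixed $d$, we determine the whole nef cone and the whole pseudoeffective cone of $C^d$, up to an error which tends to zero as $g\to\infty$. Nefness is decided by the top self-intersection numbers on the finitely many types of subvarieties defined by equations $x_i=x_j$ and $x_i=\mathrm{const}$. Up to the same error, every pseudoeffective class is the sum of a nef class and a non-negative combination of diagonals. The limiting inequalities are given by the multivariate matching polynomial.
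\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth complex projective curve of genus $g\geq 2$, and let $x_1,x_2:B\to C$ be two distinct maps from another such curve, of degrees $\rho_1$ and $\rho_2$. By the Castelnuovo--Severi inequality, the number of points where $x_1$ and $x_2$ agree is at most
\[\rho_1+\rho_2+2g\sqrt{\rho_1\rho_2}.\]
Inequalities of this kind amount to the nefness of divisor classes on $C\times C$, and such classes are at the heart of Vojta's proof of the Mordell conjecture over function fields~\cite{Voj}.

For a very general curve the factor $g$ can essentially be replaced by $\sqrt g$. Write $f_1,f_2$ for the classes of the fibres of $C\times C$ and $\delta$ for the diagonal. Kouvidakis~\cite{Kou} proved that $(1+g/\lfloor\sqrt g\rfloor)(f_1+f_2)-\delta$ is nef, while positivity of the self-intersection forces the coefficient to be at least $1+\sqrt g$. For large $g$, Ciliberto--Kouvidakis~\cite{CK} and Ross~\cite{Ross} derived the exact value $1+\sqrt g$ from Nagata's conjecture, of which a proof has recently appeared~\cite{OAI,Tev}. Non-symmetric classes were studied by Fulger--Murayama~\cite{FM}.

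\medskip

Much less is known about the higher powers $C^d$. For very general $C$, the N\'eron--Severi space $N^1(C^d)_\R$ has dimension $d(d+1)/2$. A basis is given by the fibres $f_i$ of the projections and the diagonals $\delta_{ij}=\{x_i=x_j\}$. The plane of symmetric classes has been studied through the symmetric product, see~\cite{Kou,Pac,Mus}. Outside this plane one has classes pulled back from $C\times C$ or from the Jacobian, and the nef classes constructed on $C^d$ in~\cite{FM}. We are not aware of a description, even an asymptotic one, of the full nef or pseudoeffective cone for any $d\geq3$. In this paper we give an asymptotic description of both cones for every $d$.

\medskip

Call a positive-dimensional subvariety of $C^d$ \emph{standard} if it is defined by equations of the form $x_i=x_j$ and $x_i=\mathrm{const}$. Call it a \emph{coordinate subvariety} if only equations of the second form are used. We include $C^d$ itself. There are finitely many standard subvarieties up to numerical equivalence. Put $f=f_1+\dots+f_d$, and for a class $L$ put $|L|=L\cdot f^{d-1}/(d-1)!$.

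\begin{thm}\label{thm:nef}
For every $d\geq 2$ and $\varepsilon>0$ there is an integer $g_0$ with the following property. Let $C$ be a very general curve of genus $g\geq g_0$, and let $L\in N^1(C^d)_\R$ satisfy
\[L^{\dim Y}\cdot Y\geq 0\qquad\text{for every standard subvariety } Y.\]
Then $L+\varepsilon|L|f$ is nef.
\end{thm}

Every nef class satisfies the hypothesis. In the hyperplane $|L|=1$, the nef cone therefore lies between an explicit semialgebraic set and the image of that set under the homothety of centre $f/d$ and ratio $1/(1+d\varepsilon)$. The pseudoeffective cone has a description of the same kind.

\begin{thm}\label{thm:eff}
For every $d\geq2$ and $\varepsilon>0$ there is an integer $g_0$ such that the following holds for a very general curve $C$ of genus $g\geq g_0$. Let $\mathcal P$ be the set of classes $L$ with $L^{\dim Y}\cdot Y\geq0$ for every coordinate subvariety $Y$ of $C^d$.
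\begin{itemize}
\item[(a)] If $L\in\mathcal P$, then $L+\varepsilon|L|f$ is the sum of a nef class and a non-negative combination of the $\delta_{ij}$. In particular it is pseudoeffective.
\item[(b)] If $L$ is pseudoeffective, then $L+\varepsilon|L|f$ is the sum of a class in $\mathcal P$ and a non-negative combination of the $\delta_{ij}$.
\end{itemize}
\end{thm}

Both theorems are asymptotic. We do not determine the exact boundary of either cone in a fixed genus.

\medskip

The main work is the construction of enough nef classes. Let $a=(a_i)$ and $w=(w_{ij})$, with $w_{ij}=w_{ji}$, be real weights on the vertices and edges of the complete graph on $[d]=\{1,\dots,d\}$. For $S\subseteq[d]$, the \emph{matching polynomial} of Heilmann--Lieb~\cite{HL} is
\[P_S(a,w)=\sum_{\mathfrak m}\ \prod_{ij\in \mathfrak m}(-w_{ij}^2)\prod_{i\in S\text{ not covered by }\mathfrak m}a_i,\]
where $\mathfrak m$ runs over the sets of pairwise disjoint edges inside $S$. In particular $P_\emptyset=1$. We call $(a,w)$ \emph{admissible} if $P_S(a,w)>0$ for all $S$ and $w_{ij}>0$ for all $i\neq j$.

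\begin{thm}\label{thm:match}
Let $(a,w)$ be admissible. If $g$ is large enough and $C$ is very general of genus $g$, then the class
\[\sqrt g\,\sum_i a_if_i-\sum_{i<j}w_{ij}\delta_{ij}\]
is nef on $C^d$.
\end{thm}

For $d=3$ and positive weights, admissibility means that
\[\frac{w_{12}^2}{a_1a_2}+\frac{w_{13}^2}{a_1a_3}+\frac{w_{23}^2}{a_2a_3}<1.\]
Even complete knowledge of the nef cone of $C\times C$ would not produce all these classes. Indeed, as $g\to\infty$, sums of nef classes pulled back from $C\times C$ only give weights with $2\sum_{i<j}w_{ij}\leq\sum_i a_i$. When all $a_i=1$, this bounds the average of the $w_{ij}$ by $1/(d-1)$. On the other hand, the recursion~\eqref{eq:ratio} below shows that any weights $0<w_{ij}\leq 1/(2\sqrt{d-1})$ are then admissible.

\medskip

The proof of Theorem~\ref{thm:match} has three steps. First we bound the multiplicities of a curve in $(\PP^1)^d$ along very general codimension two subvarieties, chosen independently for each pair of coordinates. The matching polynomial appears here, through an induction on $d$. A nodal curve, however, imposes the same subvarieties on every pair of coordinates. In the second step we recover independence by gathering the branches of the nodes into many clusters. Two coordinates may still fall into the same cluster, and we compensate for this by using the negativity of the diagonal of a curve of large genus. In the third step we smooth the nodes.

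\medskip

Several of the ingredients have earlier sources. The passage from nodal curves to blown-up products is due to Ciliberto--Kouvidakis~\cite{CK} and Ross~\cite{Ross} for $d=2$, and is also used in~\cite{FM}. Lemma~\ref{lem:points} is an elementary form of the moving curve argument of Xu~\cite{Xu} and K\"uchle~\cite{Kuc}. Lemma~\ref{lem:centre} is the argument of Kouvidakis~\cite{Kou}. The recursion for ratios of matching polynomials comes from~\cite{HL,God}, and admissibility is an instance of Shearer's condition in the Lov\'asz local lemma~\cite{She}. Proposition~\ref{prop:indep} is an analogue for nef divisors of the theorem of He--Li--Sun--Zhang~\cite{HLSZ} that Shearer's bound is tight for generic subspaces of a tensor product. Its proof borrows the idea of splitting one factor into pieces, one for each condition on that factor. We do not use Nagata's conjecture.

\medskip

The next three subsections fix notation and collect the elementary facts we need.

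\subsection{Divisor classes on $C^d$}\label{sec:classes}
Put $p_{ij}=f_i+f_j-\delta_{ij}$. We use the coordinates
\[L(a,w)=\sum_i a_if_i+\frac1{\sqrt g}\sum_{i<j}w_{ij}\,p_{ij}.\]
The degree of $L(a,w)$ on the $i$-th coordinate curve is $a_i$, so $|L(a,w)|=\sum a_i$.

Restriction to $x_i=\mathrm{const}$ deletes the index $i$. Restriction to $\delta_{ij}\simeq C^{d-1}$ merges $i$ and $j$ into one index, whose weights are
\begin{equation}\label{eq:merge}
a_i+a_j+2\sqrt g\,w_{ij}\qquad\text{and}\qquad w_{ik}+w_{jk}\quad(k\neq i,j).
\end{equation}

Let $Y_S$ be a coordinate subvariety with free coordinates $S$, and put $V_S(a,w)=L(a,w)^{|S|}\cdot Y_S/|S|!$. The class $-p_{ij}$ is the K\"unneth component of the diagonal in $H^1\otimes H^1$. Hence a monomial in the $f_i$ and $p_{ij}$ has non-zero degree on $Y_S$ only if every index of $S$ occurs either in exactly one $f$ or in exactly two $p$'s. The $p$'s then form disjoint cycles. By the Lefschetz trace formula, a cycle of length $\ell\geq2$ contributes $(-1)^{\ell-1}2g$. This gives
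\[V_S(a,w)=\sum_{\sigma\in\mathfrak S(S)}\mathrm{sgn}(\sigma)\prod_{\sigma(i)=i}a_i\prod_{\sigma(i)\neq i}w_{i\sigma(i)}\prod_{\substack{\text{cycles of }\sigma\\ \text{of length }\ell\geq2}}g^{1-\ell/2}.\]
Together with~\eqref{eq:merge}, this makes the hypotheses of Theorems~\ref{thm:nef} and~\ref{thm:eff} explicit. Only the involutions contribute in the limit, so
\begin{equation}\label{eq:limit}
V_S\longrightarrow P_S\quad\text{coefficientwise as }g\to\infty .
\end{equation}

\subsection{Test curves and degenerations}\label{sec:models}
A \emph{test curve} in a projective scheme is a morphism $\beta$ to it from a smooth connected projective curve $B$. A class is nef if and only if it has non-negative degree on every test curve. For a test curve in a product of curves, we write $x_i$ for its coordinates and $\rho_i$ for their degrees. If the $i$-th factor is reducible, $\rho_i$ is the degree over a component containing $x_i(B)$.

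Let $Z$ be a finite subset of a product of two smooth curves, and let $(x,y)$ be a test curve in that product. If $(x,y)$ is non-constant, let $m_Z(x,y)$ be the degree of the scheme $(x,y)^{-1}(Z)$. This is the sum of the multiplicities of the image at the points of $Z$, times the degree of $B$ over the image. If $(x,y)$ is constant, put $m_Z(x,y)=0$.

\subsubsection{Semicontinuity}
Let $\cX\to T$ be a projective morphism to an irreducible variety. A real combination of line bundles which is nef on one fibre is nef on the very general fibre. This follows from the openness of ampleness~\cite[Theorem 1.2.17 and Proposition 1.4.14]{Laz}. Apply it to the countably many rational combinations of the $f_i$ and $\delta_{ij}$, and take limits. We find that for a very general curve $C$, every real combination which is nef for some smooth curve of genus $g$ is nef for $C$. From now on, a very general curve is one with this property for all $d$, and whose Jacobian has endomorphism ring $\mathbb Z$.

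\subsubsection{Models}
Let $\cD_1,\dots,\cD_d\to T$ be flat projective families of curves with smooth connected general fibre, and put $X=\cD_1\times_T\dots\times_T\cD_d$. Suppose we are given finitely many non-zero ideal sheaves, each on one of the products $\cD_i\times_T\cD_j$. Blow up each ideal, base change the blow-up to $X$, and take the fibre product of the results over $X$. We call this projective $T$-scheme $\cX$ the \emph{model} defined by the ideals.

The exceptional divisor of an ideal $\cI$ on $\cD_i\times_T\cD_j$ gives a line bundle $\cO(E)$ on $\cX$. For a test curve $\beta$ in a fibre $\cX_t$, the following hold.
\begin{itemize}
\item[(B1)] The line bundle $\beta^*\cO(-E)$ is a quotient of $(x_i,x_j)^*\cI$.
\item[(B2)] If the inverse image under $(x_i,x_j)$ of the zero scheme of $\cI$ is finite, then $E\cdot\beta$ is its degree.
\item[(B3)] If $(x_i,x_j)$ is constant, then $E\cdot\beta\leq0$, since $-E$ is relatively ample on the blow-up.
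\end{itemize}
Conversely, suppose that a test curve in $X_t$ is in case (B2) or (B3) for each ideal. Then it lifts to $\cX_t$. In case (B3) we can choose a constant lift to the blow-up, so that $E\cdot\beta=0$.

\begin{lemma}\label{lem:general}
Let $D$ be a smooth curve, let $L\in N^1(D^d)_\R$, and let $w_{ij}\geq 0$. For $i<j$, let $Z_{ij}\subset D\times D\times T$ be a union of disjoint sections over an irreducible variety $T$. Let $\cX$ be the model defined by their ideals, with exceptional classes $E_{ij}$. Then the inequality
\[\sum_{i<j}w_{ij}\,m_{Z_{ij}(t)}(x_i,x_j)\leq L\cdot\beta\]
holds for all test curves $\beta$ in $D^d$ if and only if $L-\sum w_{ij}E_{ij}$ is nef on $\cX_t$. If this is the case for one $t$, it is the case for very general $t$.
\end{lemma}

\begin{proof}
By (B2) and (B3), every lift of $\beta$ has $E_{ij}\cdot\beta\leq m_{Z_{ij}(t)}(x_i,x_j)$, and some lift gives equality for all pairs. The last assertion is semicontinuity.
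\end{proof}

\subsection{Matching polynomials}
For $j\in S$, sorting the matchings according to the edge at $j$ gives
\begin{equation}\label{eq:rec}
P_S=a_jP_{S\setminus j}-\sum_{k\in S\setminus j}w_{jk}^2P_{S\setminus\{j,k\}}.
\end{equation}
Thus $P_S$ is affine in $a_j$, with derivative $P_{S\setminus j}$. Write $\one=(1,\dots,1)$.

\begin{lemma}\label{lem:boundary}
Suppose that $P_S(a,w)\geq0$ for all $S\subseteq[d]$.
\begin{itemize}
\item[(1)] For $t>0$ we have $P_S(a+t\one,w)>0$ for all $S$.
\item[(2)] If all $w_{ij}$ are positive, then $P_S(a,w)>0$ for all $S\neq[d]$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) We have $P_S(a+t\one,w)=\sum_{S'\subseteq S}t^{|S\setminus S'|}P_{S'}(a,w)\geq t^{|S|}$.

(2) Otherwise there is a set $S\neq[d]$ which is minimal with $P_S=0$, and it is non-empty. For $j\notin S$, formula~\eqref{eq:rec} gives $P_{S\cup j}=-\sum_{k\in S}w_{jk}^2P_{S\setminus k}<0$, a contradiction.
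\end{proof}

\begin{lemma}\label{lem:lower}
Let $(a,w)$ be admissible and $d\geq2$. There are $b_1,\dots,b_{d-1}>0$ with
\[\sum_{j<d}\frac{w_{jd}^2}{b_j}\leq a_d\]
such that, for each $j<d$, the weights on $[d-1]$ obtained by replacing the single entry $a_j$ by $a_j-b_j$ are admissible.
\end{lemma}

\begin{proof}
For $j\in S$ put $r(S,j)=P_S/P_{S\setminus j}>0$. By~\eqref{eq:rec},
\begin{equation}\label{eq:ratio}
r(S,j)=a_j-\sum_{k\in S\setminus j}\frac{w_{jk}^2}{r(S\setminus j,k)}.
\end{equation}
By induction on $|S'|$, this shows that $r(S,j)\geq r(S',j)$ whenever $j\in S\subseteq S'$.

Since $r([d],d)>0$, we can choose $b_j$ slightly smaller than $r([d-1],j)$ so that the required inequality holds. Lowering $a_j$ by $b_j$ does not change $P_S$ if $j\notin S$. If $j\in S\subseteq[d-1]$, it changes $P_S$ into $P_{S\setminus j}\,(r(S,j)-b_j)$, which is positive.
\end{proof}

\section{Independent configurations and matching polynomials}

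In this section each pair of coordinates has its own very general set of points. We begin with a single pair.

\begin{lemma}\label{lem:points}
Let $D$ be a smooth curve, and let $Y$ be either $D\times D$ or its diagonal. Let $Z\subset Y$ consist of $n$ very general points. Then, for all real $\lambda,\lambda'\geq1$ with $2\lambda\lambda'\geq n+2$, every test curve in $D\times D$ whose image is different from $Y$ satisfies
\[m_Z(x_1,x_2)\leq\lambda\rho_1+\lambda'\rho_2 .\]
\end{lemma}

\begin{proof}
Fix a numerical class and integers $m_1,\dots,m_n\geq0$. Consider the tuples $(z_1,\dots,z_n)\in Y^n$ for which some integral curve in this class has multiplicity at least $m_\alpha$ at each $z_\alpha$. They form a constructible set, and there are countably many such sets. A very general tuple lies in the interior of each of these sets which contains it.

We may assume that the test curve is the normalization of an integral curve $\Gamma\neq Y$. Let $m_1\leq\dots\leq m_k$ be its non-zero multiplicities at the points of $Z$, attained at $z_1,\dots,z_k$. If $k\leq1$, then $m_Z\leq\max(\rho_1,\rho_2)$, as one sees by intersecting with a fibre different from $\Gamma$.

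Suppose that $k\geq2$. Move $z_1$ to a general point of $Y$, which is outside $\Gamma$, and keep the other points fixed. By the first paragraph there is an integral curve $\Gamma'\equiv\Gamma$ through the new point, with multiplicity at least $m_\alpha$ at $z_\alpha$ for $\alpha\geq2$. Since $\Gamma'\neq\Gamma$, the Hodge index theorem gives
\[2\rho_1\rho_2\geq\Gamma^2=\Gamma\cdot\Gamma'\geq\sum_{\alpha\geq2}m_\alpha^2\geq\frac{k-1}{k}\sum_\alpha m_\alpha^2\geq\frac{k-1}{k^2}\,m_Z^2 .\]
As $k^2/(k-1)\leq n+2$, we obtain $m_Z\leq 2\sqrt{\lambda\lambda'\rho_1\rho_2}\leq\lambda\rho_1+\lambda'\rho_2$.
\end{proof}

\begin{prop}\label{prop:indep}
Let $(a,w)$ be admissible, let $n$ be large enough, and put $\nu=\sqrt{(n+2)/2}$. Let $(Z_{ij})_{i<j}$ be a very general collection of $n$-point subsets of $\PP^1\times\PP^1$. Then every test curve in $(\PP^1)^d$ satisfies
\[\sum_{i<j}w_{ij}\,m_{Z_{ij}}(x_i,x_j)\leq\nu\sum_ia_i\rho_i .\]
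\end{prop}

\begin{proof}
We use induction on $d$, the case $d=1$ being trivial. By Lemma~\ref{lem:general}, it is enough to find one collection for which the inequality holds.

Take $b_1,\dots,b_{d-1}$ from Lemma~\ref{lem:lower}, and choose the $Z_{ik}$ with $i<k<d$ very general. By induction, for every $j<d$ and every test curve,
\begin{equation}\label{eq:ind}
\sum_{i<k<d}w_{ik}\,m_{Z_{ik}}(x_i,x_k)\leq\nu\sum_{i<d}a_i\rho_i-\nu b_j\rho_j .
\end{equation}

We degenerate the last factor only. Let $\cD_i=\PP^1\times\mathbb A^1$ for $i<d$. Let $\cD_d$ be the blow-up of $\PP^1\times\mathbb A^1$ at $d-1$ distinct points $(q_j,0)$, with $q_j\in\mathbb C$. Its special fibre consists of a main component and exceptional curves $T_1,\dots,T_{d-1}$. If $z$ and $t$ are the coordinates on $\PP^1$ and $\mathbb A^1$, then $(z-q_j)/t$ is a coordinate on $T_j$.

Choose $n$ very general points $(u,v)\in\PP^1\times T_j$, and extend them to the sections $t\mapsto(u,q_j+tv)$ of $\cD_j\times_{\mathbb A^1}\cD_d$. Call the union of these sections $Z_{jd}$. The sets $Z_{ik}$ with $k<d$ are kept constant. Let $\cX$ be the model defined by all these subschemes.

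Let $H$ be the pull-back to $\cD_d$ of a class of degree $\nu a_d$ on $\PP^1$, minus $\sum_j(\nu w_{jd}^2/b_j)T_j$. It has degree $\nu w_{jd}^2/b_j$ on $T_j$, and non-negative degree on the main component. We claim that
\[\nu\sum_{i<d}a_if_i+H-\sum_{i<k\leq d}w_{ik}E_{ik}\]
is nef on $\cX_0$.

Let $\beta$ be a test curve in $\cX_0$. If $x_d$ maps into the main component, then $E_{id}\cdot\beta=0$ for all $i$, and~\eqref{eq:ind} suffices. Otherwise $x_d$ maps into some $T_j$, and $E_{id}\cdot\beta=0$ for $i\neq j$. Apply Lemma~\ref{lem:points} with $\lambda=\nu b_j/w_{jd}$ and $\lambda'=\nu w_{jd}/b_j$, which are both at least $1$ for large $n$. It gives
\[w_{jd}\,E_{jd}\cdot\beta\leq\nu b_j\rho_j+H\cdot\beta .\]
Adding~\eqref{eq:ind} proves the claim.

By semicontinuity the class is nef on $\cX_t$ for some $t\neq0$. By Lemma~\ref{lem:general}, this fibre provides the required collection.
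\end{proof}

\section{Independent configurations vs symmetric configurations}

We now prove an inequality in which all pairs of coordinates use the same set of points. The price is that $\PP^1$ is replaced by a curve of positive genus.

\begin{defi}
A \emph{symmetric configuration of size $N$} on a smooth curve $D$ is a set
\[Z=\{(u_\alpha,v_\alpha),\,(v_\alpha,u_\alpha):1\leq\alpha\leq N\}\subset D\times D,\]
where the $2N$ points $u_\alpha,v_\alpha$ are distinct.
\end{defi}

\begin{lemma}[Kouvidakis~\cite{Kou}]\label{lem:centre}
For every $h\geq2$ there is a smooth curve $D$ of genus $h$ such that every test curve $\beta$ in $D\times D$ satisfies $\delta\cdot\beta\leq(\sqrt h+2)(\rho_1+\rho_2)$.
\end{lemma}

\begin{proof}
Let $D\to\PP^1$ be a simply branched cover of genus $h$ and degree $k=\lceil\sqrt h\rceil+1$. Its monodromy group is the full symmetric group. Hence $D\times_{\PP^1}D$ is the union of the diagonal and an integral curve $\Gamma\equiv k(f_1+f_2)-\delta$. An integral curve other than $\Gamma$ meets $\Gamma$ non-negatively, so it satisfies $\delta\cdot\beta\leq k(\rho_1+\rho_2)$. For $\Gamma$ itself, $\delta\cdot\Gamma=2h+2k-2$ and $\rho_1+\rho_2=2k-2$. The ratio is $1+h/(k-1)\leq1+\sqrt h$.
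\end{proof}

\begin{prop}\label{prop:sym}
Let $(a,w)$ be admissible and let $g$ be large enough. There are a smooth curve $D$ of genus $h$, with $2\leq h<g$, and a symmetric configuration $Z$ of size $g-h$ on $D$, such that every test curve $\beta$ in $D^d$ satisfies
\[\sum_{i<j}w_{ij}\bigl(\delta_{ij}\cdot\beta+m_Z(x_i,x_j)\bigr)\leq\sqrt g\,\sum_ia_i\rho_i .\]
\end{prop}

\begin{proof}
We choose parameters, construct a model with a divisor class on it, and check that this class is nef on the special fibre.

\medskip
\noindent\emph{Parameters.} Admissibility is an open condition, so we can fix $a'$ with $a_i'<a_i$ for all $i$ and $(a',w)$ admissible. Put $W=\sum_{i<j}w_{ij}$ and $n=\lceil g^{1/5}\rceil$. Let $M$ be the largest integer with $n\binom M2\leq g-g^{4/5}$, and set
\[h=g-n\binom M2,\qquad\nu=\sqrt{\frac{n+2}2},\qquad\mu=2W\nu^2,\]
\[b=W(\sqrt h+2)+\mu\sqrt{\frac{M+2}2},\qquad\sigma_i=\nu a_i'+W .\]
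As $g\to\infty$ we have $M\sim\sqrt2\,g^{2/5}$, $h\sim g^{4/5}$, $M\nu\sim\sqrt g$, $\mu=O(g^{1/5})$ and $b=O(g^{2/5})$. For large $g$ it follows that
\begin{align}
\mu M&\leq w_{ij}(2h-2)&&\text{for all }i<j,\label{eq:par1}\\
(d-1)b+M\sigma_i&\leq\sqrt g\,a_i&&\text{for all }i.\label{eq:par2}
\end{align}

\medskip
\noindent\emph{The model.} Take $D$ from Lemma~\ref{lem:centre}. Choose very general points $q_1,\dots,q_M\in D$, and put $Q=\{(q_c,q_c):1\leq c\leq M\}$. Let $(T,0)$ be a smooth pointed curve with local parameter $t$, and let $\cD$ be the blow-up of $D\times T$ at the points $(q_c,0)$. Its special fibre is $D$ with rational tails $T_1,\dots,T_M$ attached.

For each $c<c'$ choose a set $Z_{cc'}\subset T_c\times T_{c'}$ of $n$ points, and let $Z_{c'c}$ be its transpose. Take the whole collection very general. Then the coordinates of the chosen points are distinct and avoid the nodes, and each $Z_{cc'}$ satisfies Lemma~\ref{lem:points}. Moreover, for every $U\subseteq[d]$ and every injection $c:U\to\{1,\dots,M\}$, the sets $Z_{c(i)c(j)}$, for $i<j$ in $U$, vary independently. So we may assume that they satisfy Proposition~\ref{prop:indep} for the restriction of $(a',w)$ to $U$.

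After replacing $T$ by an \'etale neighbourhood of $0$, the coordinates of the chosen points extend to disjoint sections of $\cD$. We obtain a union of sections $\mathcal Z\subset\cD\times_T\cD$ whose special fibre is $\bigcup_{c\neq c'}Z_{cc'}$. Its other fibres are symmetric configurations of size $n\binom M2=g-h$ on $D$.

Let $\mathfrak a$ be the ideal of $\bigsqcup_cT_c\times T_c$ in $\cD\times_T\cD$. Near $T_c\times T_c$, it is the image of
\begin{equation}\label{eq:a}
\mathrm{pr}_1^*\cO(-T_c)\oplus\mathrm{pr}_2^*\cO(-T_c)\longrightarrow\cO .
\end{equation}
Take $d$ copies of $\cD$. Let $\cX$ be the model defined by the ideal of $\mathcal Z$ and by $\mathfrak a$ on every pair of factors, and denote the exceptional classes by $E_{ij}$ and $A_{ij}$ respectively. We still write $\delta_{ij}$ for the pull-back to $\cX$ of the diagonal class of $D\times D$.

Let $H_i$ be the pull-back to the $i$-th copy of $\cD$ of a class of degree $(d-1)b+M\sigma_i$ on $D$, minus $\sigma_i\sum_cT_c$. On the special fibre it has degree $(d-1)b$ on $D$ and degree $\sigma_i$ on each tail. Put
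\[\Lambda=\sum_iH_i-\sum_{i<j}\bigl(w_{ij}\delta_{ij}+w_{ij}E_{ij}+\mu A_{ij}\bigr).\]

It suffices to show that $\Lambda$ is nef on $\cX_0$. Indeed, it is then nef on some other fibre, where the $A_{ij}$ are trivial. The proposition follows from Lemma~\ref{lem:general} and~\eqref{eq:par2}.

\medskip
\noindent\emph{Nefness on the special fibre.} Let $\beta:B\to\cX_0$ be a test curve. Call an index $i$ \emph{central} if $x_i(B)$ is not contained in a tail. Say that $i$ has \emph{colour $c$} if $x_i(B)\subseteq T_c$ and $x_i$ is not the constant map to the node of $T_c$. For the remaining indices, $x_i$ is constant at a node.

Let $\bar x_i:B\to D$ be the composition of $x_i$ with the contraction of the tails, and let $\bar\rho_i$ be its degree. The map $\bar x_i$ is constant unless $i$ is central. We have
\begin{equation}\label{eq:H}
\sum_iH_i\cdot\beta=b\sum_{i<j}(\bar\rho_i+\bar\rho_j)+\sum_{i\text{ coloured}}\sigma_i\rho_i .
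\end{equation}

\begin{claim*}[1]
For every pair $i<j$ we have $(w_{ij}\delta_{ij}+\mu A_{ij})\cdot\beta\leq b(\bar\rho_i+\bar\rho_j)$. If $i$ and $j$ have the same colour, the left hand side is at most $-\mu\max(\rho_i,\rho_j)$.
\end{claim*}

\noindent\emph{Proof of Claim (1).} Suppose first that one of $i,j$ is central. Near the node, $T_c$ is defined by the pull-back of a local coordinate of $D$ at $q_c$. Hence $x_k^{-1}(T_c)=\bar x_k^{-1}(q_c)$ as subschemes of $B$, for every index $k$. The inverse image of the zero scheme of $\mathfrak a$ is therefore $(\bar x_i,\bar x_j)^{-1}(Q)$, which is finite. By (B2),
\[A_{ij}\cdot\beta=m_Q(\bar x_i,\bar x_j).\]
If the image of $(\bar x_i,\bar x_j)$ is the diagonal of $D\times D$, the left hand side of the claim is $\bar\rho_i\,(w_{ij}(2-2h)+\mu M)$. This is non-positive by~\eqref{eq:par1}. Otherwise, apply Lemma~\ref{lem:centre} to the first term, and apply Lemma~\ref{lem:points} to $Q$ with $\lambda=\lambda'=\sqrt{(M+2)/2}$. The bound follows from the definition of $b$.

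Now suppose that neither index is central, so that $\delta_{ij}\cdot\beta=0$. If $x_i$ and $x_j$ map to different tails, then $A_{ij}\cdot\beta=0$. If both map to $T_c$, then (B1) and~\eqref{eq:a} give a surjection
\[x_i^*\cO(-T_c)\oplus x_j^*\cO(-T_c)\longrightarrow\beta^*\cO(-A_{ij}).\]
Since $T_c^2=-1$, the two summands have degrees $\rho_i$ and $\rho_j$. At least one of them maps non-trivially, so $A_{ij}\cdot\beta\leq0$.

If both indices have colour $c$, a general point of $B$ maps away from the node in both coordinates. There the element $t$ generates both copies of $\cO(-T_c)$, and it also generates $\mathfrak a$. So both summands map non-trivially, and $-A_{ij}\cdot\beta\geq\max(\rho_i,\rho_j)$. This proves Claim (1).

\medskip

Let $U$ be the set of coloured indices whose colour is shared with no other index, and let $U'$ be the set of the other coloured indices. Every element of $U'$ belongs to a pair of indices of the same colour. Since $\max(\rho_i,\rho_j)\geq(\rho_i+\rho_j)/2$, summing Claim (1) over all pairs gives
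\begin{equation}\label{eq:sumA}
\sum_{i<j}(w_{ij}\delta_{ij}+\mu A_{ij})\cdot\beta\leq b\sum_{i<j}(\bar\rho_i+\bar\rho_j)-W\nu^2\sum_{i\in U'}\rho_i .
\end{equation}

\begin{claim*}[2]
We have
\[\sum_{i<j}w_{ij}E_{ij}\cdot\beta\leq\sum_{i\in U\cup U'}\sigma_i\rho_i+W\nu^2\sum_{i\in U'}\rho_i .\]
\end{claim*}

\noindent\emph{Proof of Claim (2).} We have $E_{ij}\cdot\beta=0$ unless $i$ and $j$ have distinct colours $c$ and $c'$. In that case $E_{ij}\cdot\beta\leq m_{Z_{cc'}}(x_i,x_j)$. By Proposition~\ref{prop:indep}, the pairs inside $U$ contribute at most $\nu\sum_{i\in U}a_i'\rho_i$.

In every other contributing pair, one index, say $i$, lies in $U'$. Lemma~\ref{lem:points} with $\lambda=\nu^2$ and $\lambda'=1$ gives $E_{ij}\cdot\beta\leq\nu^2\rho_i+\rho_j$. So these pairs contribute at most
\[W\nu^2\sum_{i\in U'}\rho_i+W\sum_{j\in U\cup U'}\rho_j .\]
Since $\sigma_i=\nu a_i'+W$, this proves Claim (2).

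\medskip

Adding~\eqref{eq:sumA} to Claim (2) and comparing with~\eqref{eq:H}, we get $\Lambda\cdot\beta\geq0$.
\end{proof}

\section{Symmetric configurations and nodal curves}

In this section we glue the pairs of a symmetric configuration and smooth the resulting nodes.

Let $Z$ be a symmetric configuration on a curve $D$ of genus at least $2$. Let $C_0$ be the stable curve obtained by identifying $u_\alpha$ with $v_\alpha$ for each $\alpha$. Choose a projective smoothing $\cC\to T$ of $C_0$ over a smooth pointed curve, with a section through a smooth point of $C_0$. Take $d$ copies of $\cC$. Let $\cX$ be the model defined by the ideal $\cI$ of the diagonal of $\cC\times_T\cC$ on every pair of factors, with exceptional classes $G_{ij}$. For $t\neq0$ we have $\cX_t=C_t^d$ and $G_{ij}=\delta_{ij}$.

\begin{lemma}\label{lem:node}
Let $\beta:B\to\cX_0$ be a test curve, and let $y_i:B\to D$ be any lifts of its coordinates $x_i:B\to C_0$. Then
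\[G_{ij}\cdot\beta\leq\deg\,(y_i,y_j)^*\delta+m_Z(y_i,y_j).\]
\end{lemma}

\begin{proof}
If $x_i$ and $x_j$ are both constant, this is (B3).

Suppose that $x_i=x_j$ is non-constant, so that $y_i=y_j$. Then $(x_i,x_j)^*\cI=x_i^*\Omega_{C_0}$. The normalization $D\to C_0$ is unramified, so this sheaf surjects onto $y_i^*\Omega_D$, with torsion kernel. Thus $y_i^*\Omega_D$ is its only invertible quotient. By (B1), $G_{ij}\cdot\beta=-\deg y_i^*\Omega_D=\deg\,(y_i,y_j)^*\delta$.

In the remaining case (B2) applies, and we compute the inverse image of the diagonal of $C_0\times C_0$ locally. Away from the nodes, it agrees with the inverse image of the diagonal of $D\times D$. At a node, write $C_0$ as $\xi\eta=0$, where $\xi$ and $\eta$ are local coordinates of $D$ at $u_\alpha$ and $v_\alpha$. The inverse image ideal is generated by
\[\xi\circ x_i-\xi\circ x_j\qquad\text{and}\qquad\eta\circ x_i-\eta\circ x_j .\]
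At a point of $B$ where $y_i$ and $y_j$ lie on the same branch, one generator vanishes and the other is the pull-back of the equation of the diagonal of $D\times D$. At a point where they lie on different branches, the two generate the pull-back of the maximal ideal of $(u_\alpha,v_\alpha)$ or $(v_\alpha,u_\alpha)$. Summing over the points of $B$ gives equality in this case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:match}]
Take $D$ and $Z$ from Proposition~\ref{prop:sym}, so that $C_0$ has arithmetic genus $g$. Use the section of $\cC$ to define the classes $f_i$ on $\cX$. The coordinates of any test curve in $\cX_0$ lift to $D$. By Lemma~\ref{lem:node} and Proposition~\ref{prop:sym}, the class $\sqrt g\sum a_if_i-\sum w_{ij}G_{ij}$ is nef on $\cX_0$. By semicontinuity it is nef on $C_t^d$ for some smooth fibre $C_t$. It is therefore nef for a very general curve of genus $g$.
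\end{proof}

\section{Proof of the descriptions of the two cones}

It remains to pass from the individual classes of Theorem~\ref{thm:match} to statements which are uniform in $L$. All curves in this section are very general. For admissible $y=(a,w)$, write
\[N_g(y)=\sum_ia_if_i-\frac1{\sqrt g}\sum_{i<j}w_{ij}\delta_{ij}.\]
This class is nef for large $g$. Its coordinates, in the sense of Section~\ref{sec:classes}, tend to $y$ as $g\to\infty$.

The next proposition puts no upper bound on the $a_i$. We need this freedom because of the factor $\sqrt g$ in~\eqref{eq:merge}.

\begin{prop}\label{prop:uniform}
Fix $d\geq1$, $R>0$ and $\varepsilon>0$, and let $g$ be large enough. Suppose that $|w_{ij}|\leq R$ for all $i<j$, and that $V_S(a,w)\geq0$ for all $S$. Then $L(a,w)+\varepsilon f$ is the sum of a nef class and a non-negative combination of the $\delta_{ij}$.
\end{prop}

\begin{proof}
Suppose that there is a sequence of counterexamples $(a,w)$ with $g\to\infty$. We have $a_i=V_{\{i\}}\geq0$. Passing to a subsequence, we may assume that $w\to w^\infty$ and that $a_i\to a_i^\infty\in[0,\infty]$. Let $F$ be the set of indices with $a_i^\infty<\infty$. By~\eqref{eq:limit}, $P_S(a^\infty,w^\infty)\geq0$ for all $S\subseteq F$.

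Put $a_i'=a_i^\infty+\varepsilon/2$ for $i\in F$, and $a_i'=\tau$ for $i\notin F$. As a polynomial in $\tau$, the quantity $P_S(a',w^\infty)$ has leading term $\tau^{|S\setminus F|}P_{S\cap F}(a',w^\infty)$. Its coefficient is positive by Lemma~\ref{lem:boundary}(1). Fix $\tau$ so large that all the $P_S(a',w^\infty)$ are positive.

The $P_S$ depend only on the squares of the edge weights. So we can choose $w_{ij}'>|w_{ij}^\infty|$ such that $(a',w')$ is admissible. Now
\[L(a,w)+\varepsilon f-N_g(a',w')=\sum_i\Bigl(a_i+\varepsilon-a_i'+\frac1{\sqrt g}\sum_{j\neq i}w_{ij}\Bigr)f_i+\sum_{i<j}\frac{w_{ij}'-w_{ij}}{\sqrt g}\,\delta_{ij}.\]
Far enough along the sequence, all the coefficients on the right are positive and $N_g(a',w')$ is nef. Since the $f_i$ are nef, this is a contradiction.
\end{proof}

In both Theorem~\ref{thm:nef} and Theorem~\ref{thm:eff}(a), the hypothesis on $L=L(a,w)$ gives $a_i\geq0$ and $w_{ij}^2\leq a_ia_j$. If $|L|=0$, then $L=0$. We may therefore assume that $|L|=1$, and then $|w_{ij}|\leq1$.

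\subsection{Proof of Theorem~\ref{thm:nef}}
Let $\Gamma\subset C^d$ be an integral curve. Let $Y\simeq C^k$ be the intersection of all the diagonals containing $\Gamma$, with $Y=C^d$ if there is none. Then $\Gamma$ lies in no diagonal of $C^k$.

The coordinate subvarieties of $C^k$ are standard subvarieties of $C^d$. By~\eqref{eq:merge}, the edge weights of $L|_Y$ are bounded in absolute value by $d^2$. Thus Proposition~\ref{prop:uniform} applies to $L|_Y$, with a bound on $g$ which depends only on $d$ and $\varepsilon$. Moreover, $f|_Y$ is a combination of the fibre classes of $C^k$ with coefficients at least $1$.

It follows that $(L+\varepsilon f)|_Y$ is the sum of a nef class and a non-negative combination of diagonals of $C^k$. Each summand has non-negative degree on $\Gamma$, so $(L+\varepsilon f)\cdot\Gamma\geq0$. \qed

\subsection{Proof of Theorem~\ref{thm:eff}}
Part (a) is Proposition~\ref{prop:uniform} with $R=1$.

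For (b), recall that a pseudoeffective class with $L\cdot f^{d-1}=0$ is zero, since $f$ is ample. So we may assume that $|L|=1$. The class $L+\frac\varepsilon2f$ is big, and is therefore represented by an effective real divisor. Remove the diagonals from this divisor, and let $L_0=L(a,w)$ be the class of what remains. We have to show that $L_0+\frac\varepsilon2f\in\mathcal P$ once $g$ is large.

We first bound $(a,w)$. We have $a_i\geq0$ and $\sum a_i\leq1+d\varepsilon/2$. The curves on which $x_i=x_j$ varies and all other coordinates are fixed cover $\delta_{ij}$, which is not a component of the remaining divisor. So $L_0$ has non-negative degree on them, and~\eqref{eq:merge} gives
\[a_i+a_j+2\sqrt g\,w_{ij}\geq0 .\]
By Theorem~\ref{thm:match} for two factors, the class $2f_i+2f_j-\delta_{ij}/\sqrt g$ is nef for large $g$. Intersecting $L_0$ with this class and with all the $f_k$, $k\neq i,j$, gives
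\[(2-g^{-1/2})(a_i+a_j)-2w_{ij}\geq0 .\]

Suppose now that there is a sequence of counterexamples with $g\to\infty$. By the bounds just obtained, we may assume that $(a,w)$ converges to a point $z$, and all the coordinates of $z$ are non-negative.

\begin{claim*}
We have $P_S(z)\geq0$ for all $S$.
\end{claim*}

Granting the claim, Lemma~\ref{lem:boundary}(1) and~\eqref{eq:limit} show that $V_S(a+\frac\varepsilon2\one,w)>0$ for all $S$, far enough along the sequence. This is the desired contradiction.

\medskip
\noindent\emph{Proof of the Claim.} Write $P=P_{[d]}$, which is homogeneous of degree $d$ in $(a,w)$. Let $y$ be admissible, and let $z'$ be a limit of coordinates of pseudoeffective classes as $g\to\infty$. These classes meet $N_g(y)^{d-1}$ non-negatively for large $g$. By~\eqref{eq:limit},
\begin{equation}\label{eq:grad}
\nabla P(y)\cdot z'\geq0 .
\end{equation}
By continuity, this also holds when $y$ is a limit of admissible points. It applies to $z'=z$ and to every admissible $z'$.

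Fix an admissible point $z^\circ$, and put $z_s=(1-s)z+sz^\circ$. For $0<s\leq1$ the edge weights of $z_s$ are positive. It suffices to show that all these points are admissible. If they are not, let $s\in(0,1)$ be the largest value for which $y=z_s$ is not admissible. Then $y$ is a limit of admissible points, so $P_S(y)\geq0$ for all $S$. By Lemma~\ref{lem:boundary}(2), $P_S(y)>0$ for $S\neq[d]$. Hence $P(y)=0$.

For small $\eta>0$, the point $z^\circ-\eta(\one,0)$ is admissible. So~\eqref{eq:grad} gives
\[\nabla P(y)\cdot z^\circ\geq\eta\sum_iP_{[d]\setminus i}(y)>0 .\]
Euler's identity now yields
\[0=d\,P(y)=(1-s)\,\nabla P(y)\cdot z+s\,\nabla P(y)\cdot z^\circ>0,\]
which is absurd. This proves the claim, and with it the theorem. \qed

\end{document}
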